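\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\inp}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Power savings for prevalent metrics]{Power-saving eigenfunction restriction estimates for prevalent metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We improve the sharp $L^q$ restriction estimates for eigenfunctions on negatively curved surfaces by a power of the frequency. The improvement holds for almost every $C^k$ metric in each conformal class, for all eigenfunctions at once, on all geodesics and, apart from one endpoint, on all curves of finite type. On every compact manifold, the same method gives power savings in the sup norm and in the remainder of the Weyl law. For almost every smooth metric it gives any prescribed subpolynomial gain. The proof controls waves for polynomially long times by using that the propagator is a holomorphic contraction in the perturbation.
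\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a compact Riemannian manifold of dimension $n\ge2$ without boundary, and put $A=\sqrt{-\Delta_g}$. We study how strongly an eigenfunction of $A$ can concentrate near a curve or a point. We work with the projections
\[
\Pi_{\lambda,T}=\mathbf 1_{[\lambda,\lambda+1/T]}(A),\qquad T\ge1 .
\]
A bound for $\Pi_{\lambda,T}$ applies to every eigenfunction with eigenvalue $\lambda$.

The case $T=1$ is well understood. H\"ormander \cite{Hor68} proved the $L^\infty$ bound $\lambda^{(n-1)/2}$, and Sogge \cite{Sog88} proved the $L^q$ bound $\lambda^{\mu(q)}$, where
\[
\mu(q)=\max\Big(\frac{n-1}2\Big(\frac12-\frac1q\Big),\ \frac{n-1}2-\frac nq\Big).
\]
Eigenfunctions are expected to be much smaller on most manifolds. To show this one must control the wave group up to a large time $T$. Parametrix constructions generally stop at $T\sim\log\lambda$, and so the known gains are logarithmic. The purpose of this article is to reach times which are a power of $\lambda$.

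\subsubsection*{Restriction estimates on negatively curved surfaces}
Let $n=2$, and let $\gamma$ be a compact $C^2$ curve, parametrized by arc length, with geodesic curvature $\kappa$. We say that $\gamma$ has \emph{type $\sigma\in\N$} if
\[
|\kappa(s)|\ge c\,\dist(s,Z)^{\sigma-1}
\]
for some $c>0$ and some nonempty finite set $Z$. We say that it has \emph{type $\infty$} if it splits into finitely many arcs on each of which $\kappa\ge0$ or $\kappa\le0$. Thus geodesics have type $\infty$, and a smooth curve whose order of contact with geodesics is at most $\sigma$ has type $\sigma$. Set
\[
\rho(q,\sigma)=\frac{1+\sigma-2/q}{2(2\sigma+1)}\quad(2\le q\le4),\qquad
\rho(q,\sigma)=\frac12-\frac1q\quad(4\le q\le\infty),
\]
where the first expression means $1/4$ if $\sigma=\infty$. For smooth metrics and curves,
\begin{equation}\label{e:OR}
\|\Pi_{\lambda,1}\|_{L^2(M)\to L^q(\gamma)}\lesssim\lambda^{\rho(q,\sigma)}.
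\end{equation}
This is due to Burq--G\'erard--Tzvetkov \cite{BGT07} for $\sigma=1,\infty$ (see also Hu \cite{Hu09}), and to Oh--Ryu \cite{OR24} in general. Oh and Ryu showed that \eqref{e:OR} is sharp when $\sigma$ is the maximal order of contact, and they predicted a gain of a power of $\log\lambda$ in negative curvature.

Logarithmic gains for geodesics, for curves of type $1$, or for large $q$ were obtained by Chen \cite{Che15}, Blair--Sogge \cite{BS18}, Xi--Zhang \cite{XZ17}, Blair \cite{Bla18} and Park \cite{Par23}. See also Zhang \cite{Zha26} for recent logarithmic bounds on spectral projections. Power savings are known in the presence of special structure: for Hecke eigenfunctions \cite{IS95,Mar16}, and on flat tori \cite{BR12}.

We prove a power saving for almost every metric, in the sense of Hunt--Sauer--Yorke \cite{HSY92}. Fix a smooth metric $g_0$ on $M$ and consider the metrics
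\[
g=e^{2\varphi}g_0,\qquad \varphi\in C^k(M),\qquad k_0\le k\le\infty .
\]
Here $k_0=k_0(n)\ge2n+2$ is a fixed integer.

\begin{defn}
A property holds for \emph{prevalent} $\varphi\in C^k(M)$ if there is a random element $X$ of a compact subset of $C^k(M)$ such that, for every $\varphi_0\in C^k(M)$, the property holds almost surely for $\varphi=\varphi_0+X$.
\end{defn}

Such a property holds on a dense set. From now on $T=T(\lambda)$ is chosen as follows.
\begin{itemize}
\item If $k<\infty$, then $T=\lambda^{1/(16k)}$.
\item If $k=\infty$, then $T$ is any fixed nondecreasing function with $T(2\lambda)\le2T(\lambda)$ and $(\log\lambda)^{16}\le T\le\lambda^{o(1)}$ for large $\lambda$.
\end{itemize}

\begin{thm}\label{thm:restr}
Let $n=2$. For prevalent $\varphi\in C^k(M)$ the following holds whenever $g$ has negative curvature. For every curve $\gamma$ of type $\sigma\in\N\cup\{\infty\}$ and every $2\le q\le\infty$ with $(q,\sigma)\ne(2,1)$,
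\begin{equation}\label{e:restr}
\|\Pi_{\lambda,T}\|_{L^2(M)\to L^q(\gamma)}\le C\lambda^{\rho(q,\sigma)}\,T^{-c},\qquad\lambda\ge2,
\end{equation}
with $C=C(g,\gamma)$ and $c=c(q,\sigma)>0$. For geodesic segments of unit length, $C$ depends only on $g$.
\end{thm}

For $\sigma=\infty$ and $q\le4$ one can take $c=1/16$. So for finite $k$, every $L^2$-normalized eigenfunction has $L^4$ norm $O(\lambda^{\frac14-\frac1{256k}})$ on every unit geodesic segment. The metric does not depend on $\lambda$, and no eigenvalue, eigenfunction or geodesic is excluded.

\subsubsection*{Sup norms and the Weyl law on general manifolds}
For pointwise estimates we need no assumption on the curvature or the dimension. Let $(u_j)$ be an orthonormal basis of eigenfunctions of $A$, with eigenvalues $\lambda_j$, and let $\mathbb B^n$ be the Euclidean unit ball.

\begin{thm}\label{thm:weyl}
Let $n\ge2$. For prevalent $\varphi\in C^k(M)$,
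\begin{equation}\label{e:sup}
\|\Pi_{\lambda,T}\|_{L^2(M)\to L^\infty(M)}\le C\lambda^{\frac{n-1}2}\,T^{-\frac12},
\end{equation}
and, uniformly in $x\in M$ as $\lambda\to\infty$,
\begin{equation}\label{e:weyl}
\sum_{\lambda_j\le\lambda}|u_j(x)|^2=\frac{|\mathbb B^n|}{(2\pi)^n}\lambda^n+O\big(\lambda^{n-1}T^{-1}\log T\big).
\end{equation}
\end{thm}

Integrating \eqref{e:weyl} gives the same remainder for the eigenvalue counting function.

For generic metrics, the remainder $o(\lambda^{n-1})$ follows from Duistermaat--Guillemin \cite{DG75}, and the sup norm bound $o(\lambda^{(n-1)/2})$ is due to Sogge--Zelditch \cite{SZ02}. B\'erard \cite{Ber77} gained $\log\lambda$ in the remainder under nonpositive curvature. The result closest to Theorem \ref{thm:weyl} is that of Canzani--Galkowski \cite{CG22}, who gained a power of $\log\lambda$ in the Weyl law for a predominant set of metrics of finite regularity. Random perturbations which depend on the frequency have been studied by Eswarathasan--Toth \cite{ET13} and Ingremeau--Vogel \cite{IV23}, among others. We are not aware of an earlier power saving for a dense set of fixed metrics.

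\begin{cor}\label{cor:Lq}
For prevalent $\varphi\in C^k(M)$ and $q>\frac{2(n+1)}{n-1}$,
\[
\|\Pi_{\lambda,T}\|_{L^2(M)\to L^q(M)}\le C\lambda^{\mu(q)}T^{-c},\qquad c=c(n,q)>0 .
\]
If $n=2$ and $g$ has negative curvature, this also holds for $2<q<6$.
\end{cor}

\begin{rem}
For $k=\infty$ the gain for eigenfunctions can be any prescribed function $\lambda^{o(1)}$, but we do not obtain a fixed power. We also do not treat the endpoint $(q,\sigma)=(2,1)$, the exponent $q=6$ in Corollary \ref{cor:Lq}, or curves whose curvature changes sign infinitely often. The theorems say nothing about an individual metric given in advance.
\end{rem}

\subsubsection*{Our strategy}
In Section \ref{sec:red} we reduce the theorems to a bound on $\inp{e^{-itA}\phi}{\phi}$ for $t\lesssim T$, where $\phi$ is a spherical wave or a thin sector of one. In Section \ref{sec:prop} we isolate one scale $1/L$ of the random perturbation, which acts as a potential $\sum\omega_i\psi_i$ with $\psi_i\ge0$. We follow $\phi$ by geometric optics only until it has spread over about $L$ disjoint tubes. For a thin sector this takes time $O(\log\lambda)$, and this is the only use of negative curvature. Each tube gives its part of the wave a random phase.

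The later evolution depends on the same random variables, so it might undo these phases. We never describe this evolution. We use only that it is holomorphic in $\omega$ and is a contraction when $\operatorname{Im}\omega_i\le0$. Section \ref{sec:hol} shows that this is enough to rule out such a cancellation, for times up to a power of $L$. The use of an imaginary shift of a positive potential goes back to Lloyd \cite{Llo69} and to spectral averaging \cite{SW86}. The moment estimate by integration by parts is in the spirit of Stein's method \cite{Cha07}.

\subsubsection*{Notations}
We write $a\lesssim b$ if $a\le Cb$ with $C$ independent of $\lambda$, and $a\sim b$ if $a\lesssim b\lesssim a$. The norm $\|\cdot\|$ is that of $L^2(M)$, and $\inp{\cdot}{\cdot}$ is linear in the first entry. Throughout, $\lambda$ is large.

\section{Reduction to return amplitudes}\label{sec:red}

\subsection{Basic considerations}
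For each dyadic $L\ge1$ fix a smooth partition of unity $(\psi_{L,i})_i$ on $M$ with $O(L^n)$ nonnegative elements. We require that the supports have $g_0$-diameter at most $1/L$ and bounded overlap, and that $\|\psi_{L,i}\|_{C^j}\lesssim_jL^j$. Let $L(\lambda)$ be the dyadic number in $[T^8,2T^8)$, and set
\[
\Lambda_L=\inf\{\lambda\ge2:L(\lambda)\ge L\},\qquad\eps_L=L^{2n+1}/\Lambda_L .
\]
If $k<\infty$, then $\Lambda_L\ge(L/2)^{2k}$, so $\eps_L\lesssim L^{-k-1}$. If $k=\infty$, then $\eps_L$ decays faster than any power of $L$. In both cases
\begin{equation}\label{e:scales}
\lambda\eps_L\ge L^{2n+1},\qquad\lambda\gtrsim L^{4n+4}\qquad\text{for }L=L(\lambda).
\end{equation}
Let $X_{L,i}$ be independent and uniformly distributed on $[-1,1]$. Fix $\varphi_0\in C^k(M)$ and put
\begin{equation}\label{e:random}
\varphi=\varphi_0+\sum_L\eps_L\sum_iX_{L,i}\psi_{L,i}.
\end{equation}
These functions form a compact subset of $C^k(M)$. We show that the theorems hold almost surely for \eqref{e:random}.

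Choose $r_1>0$ so that all the resulting metrics have injectivity radius greater than $100r_1$. Then choose $0<r_0<1/10$, and $g_0$-balls $D_x$ of a fixed radius, so that
\[
B_g(x,3r_0)\subset D_x\subset B_g(x,r_1)
\]
for all these metrics and all $x$. Fix $0\le\beta\in C_c^\infty((r_0,2r_0))$ with integral one, and set $\chi(\tau)=\int\beta(r)e^{-ir\tau}dr$. Then $|\chi|\ge1/2$ on $[-1,1]$. In geodesic polar coordinates $(r,\vartheta)$ about $x$, with volume element $J\,dr\,d\vartheta$, define the spherical wave
\[
\phi_x=e^{i\lambda r}J^{-1/2}\beta(r).
\]
If $n=2$, fix an even function $b\in C_c^\infty((-1,1))$ with $0\le b\le1$ and $b=1$ on $[-\frac12,\frac12]$, and define the sector
\[
\phi_{x,\vartheta_0,\theta}=\theta^{-1/2}\,b\big((\vartheta-\vartheta_0)/\theta\big)\,\phi_x .
\]
These functions have norm $\sim1$ and depend only on the restriction of $g$ to $D_x$. Angles are the same for $g$ and $g_0$.

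Let $\mu_x=\sum_j|u_j(x)|^2\delta_{\lambda_j}$ and $\mathcal N_x(\lambda)=\mu_x((-\infty,\lambda])$. Fix $\eta$ with $\widehat\eta\in C_c^\infty((-1,1))$ even and equal to $1$ on $[-\frac12,\frac12]$, and put $\mathcal N_x^S=\mathcal N_x*S\eta(S\,\cdot)$. We use three standard consequences of the short-time Hadamard parametrix; see \cite[Chapters 2 and 3]{Sog14}. For a constant $c_n\ne0$,
\begin{align}
\chi(A-\lambda)\delta_x&=c_n\lambda^{\frac{n-1}2}\big(\phi_x+O_{L^\infty}(\lambda^{-1})\big),\label{e:kernel}\\
\mu_x([\tau,\tau+1])&\lesssim(1+|\tau|)^{n-1},\label{e:unit}\\
\mathcal N_x^{8r_1}(\lambda)&=(2\pi)^{-n}|\mathbb B^n|\lambda^n+O(\lambda^{n-\frac32}).\label{e:short}
\end{align}
Only finitely many terms of the parametrix are needed here. So these estimates hold uniformly for our metrics once $k_0$ is large enough.

The theorems will follow from the next proposition, which is proved in Section \ref{sec:prop}.

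\begin{prop}\label{prop:main}
Almost surely, the following hold for all large $\lambda$ and all $x\in M$.
\begin{enumerate}
\item[i)] If $3r_1\le|t|\le4T$, then $|\inp{e^{-itA}\phi_x}{\phi_x}|\lesssim T^{-1}$.
\item[ii)] If $n=2$ and $g$ has negative curvature, there are $C_1>0$ and $0<\theta_0<1/10$ such that
\[
|\inp{e^{-itA}\phi}{\phi}|\lesssim T^{-1}+(\lambda\theta^2)^{-1},\qquad\phi=\phi_{x,\vartheta_0,\theta},
\]
for all $\vartheta_0$, all $\lambda^{-1/2}\le\theta\le\theta_0$ and all $C_1\log\lambda\le|t|\le4T$.
\end{enumerate}
\end{prop}

In the rest of this section we fix a metric for which these conclusions hold. Majorizing $\mathbf 1_{[0,1]}$ by a Schwartz function with Fourier support in $[-1,1]$, we have
\[
\|\Pi_{\lambda,T}\phi\|^2\lesssim\frac1T\int_{-T}^T|\inp{e^{-itA}\phi}{\phi}|\,dt .
\]
For the small times excluded in Proposition \ref{prop:main} we bound the integrand trivially. This gives
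\begin{equation}\label{e:mass}
\|\Pi_{\lambda,T}\phi_x\|^2\lesssim\frac1T,\qquad
\|\Pi_{\lambda,T}\phi_{x,\vartheta_0,\theta}\|^2\lesssim\frac{\log\lambda}T+\frac1{\lambda\theta^2},
\end{equation}
the second under the hypotheses of \emph{ii)}.

Let $u=\Pi_{\lambda,T}u$ with $\|u\|=1$. We can write $u=\overline\chi(A-\lambda)f$ with $f=\Pi_{\lambda,T}f$ and $\|f\|\le2$. By \eqref{e:kernel},
\begin{equation}\label{e:repr}
u(x)=\overline{c_n}\,\lambda^{\frac{n-1}2}\big(\inp f{\phi_x}+O(\lambda^{-1})\big).
\end{equation}

\subsection{Proof of Theorem \ref{thm:weyl}}
The bound \eqref{e:sup} follows from \eqref{e:mass} and \eqref{e:repr}. It says that $\mu_x([\lambda,\lambda+1/T])\lesssim\lambda^{n-1}/T$. We use this at frequencies in $[\lambda/2,2\lambda]$, where the values of $T$ are comparable, and we use \eqref{e:unit} elsewhere. We get
\[
|\mathcal N_x(\lambda)-\mathcal N_x^T(\lambda)|\lesssim\int(1+T|\tau-\lambda|)^{-2n-2}d\mu_x(\tau)\lesssim\lambda^{n-1}/T .
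\]
By \eqref{e:short}, it remains to estimate
\[
\mathcal N^T_x(\lambda)-\mathcal N_x^{8r_1}(\lambda)=\int m(\tau-\lambda)\,d\mu_x(\tau).
\]
Here $\widehat m(t)$ is a constant multiple of $t^{-1}(\widehat\eta(t/T)-\widehat\eta(t/8r_1))$. It is supported in $4r_1\le|t|\le T$, and all its derivatives are $O(|t|^{-1})$.

Let $\zeta=|\chi|^2$, so that $\widehat\zeta$ is supported in $[-r_0,r_0]$. Let $G(\cdot,\nu)$ be the Fourier transform of $m\,\zeta(\cdot-\nu)$. Then
\[
m(\tau)=\frac1{2\pi\|\zeta\|_{L^2}^2}\iint G(t,\nu)\,e^{it\tau}\zeta(\tau-\nu)\,dt\,d\nu .
\]
The function $G$ is supported in $3r_1\le|t|\le2T$, and $|G(t,\nu)|\lesssim_j|t|^{-1}(1+|\nu|)^{-j}$ for every $j$. For such $t$ and for $|\nu|\le\lambda/2$, \eqref{e:kernel} and Proposition \ref{prop:main} at frequency $\lambda+\nu$ give
\[
\Big|\int e^{it\tau}\zeta(\tau-\lambda-\nu)\,d\mu_x(\tau)\Big|\lesssim\lambda^{n-1}/T .
\]
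The range $|\nu|>\lambda/2$ is negligible by \eqref{e:unit}. Integrating against $G$ gives $O(\lambda^{n-1}T^{-1}\log T)$, which proves \eqref{e:weyl}.\qed

\subsection{Angular decomposition along a curve}
Let $n=2$. We split $\gamma$ into finitely many short arcs, and so we may assume that $\kappa$ does not change sign. Let $\alpha(s,y)$ be the angle from $\dot\gamma(s)$ to the geodesic joining $\gamma(s)$ to $y$. Define
\begin{align*}
Rf(s)&=\lambda^{1/2}\inp f{\phi_{\gamma(s)}},\\
R_{\le\theta}f(s)&=\lambda^{1/2}\Big\langle f,\Big[b\Big(\frac{\alpha(s,\cdot)}\theta\Big)+b\Big(\frac{\alpha(s,\cdot)-\pi}\theta\Big)\Big]\phi_{\gamma(s)}\Big\rangle
\end{align*}
for $\theta=2^{-j}\theta_0$, $j\ge0$. Put $R_\theta=R_{\le\theta}-R_{\le\theta/2}$ and $R_{2\theta_0}=R-R_{\le\theta_0}$. For each $\theta'=2^{-j}\theta_0$ we then have
\begin{equation}\label{e:decomp}
R=R_{\le\theta'}+\sum_{\theta'<\theta\le2\theta_0}R_\theta .
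\end{equation}
The following lemma is deterministic. It is a form of the $L^2$ estimates behind \eqref{e:OR}, and we prove it because our metrics and curves have limited regularity.

\begin{lem}\label{lem:flux}
We have $\|R_\theta\|^2_{L^2(M)\to L^2(\gamma)}\lesssim\theta^{-1}$. Moreover, for every subarc $I$,
\[
\|R_{\le\theta}\|_{L^2(M)\to L^2(I)}^2\lesssim\lambda\theta\,\sup\Big\{|I'|:\ I'\subset I\text{ an interval},\ \int_{I'}|\kappa|\le C\theta\Big\}.
\]
\end{lem}

\begin{proof}
For $d(\gamma(s),y)\sim r_0$ we have
\[
\partial_sd(\gamma(s),y)=-\cos\alpha,\qquad\partial_s\alpha=-\kappa+\mathfrak u\sin\alpha,
\]
where $\mathfrak u=O(1)$ is the curvature of the geodesic circle about $y$. Suppose that $|\alpha|\le\theta_0$ at some point of the arc; the case $|\alpha-\pi|\le\theta_0$ is the same. The arc is short, so $|\alpha|\le1$ on all of it. An integrating factor $E\sim1$ then gives $\partial_s(E\alpha)=-E\kappa$, and hence $E\alpha$ is monotone. This has two consequences.
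\begin{enumerate}
\item[a)] If $|\alpha|\le\theta$ at $s$ and at $s'$, then $|\int_s^{s'}\kappa|\lesssim\theta$.
\item[b)] If $\pm\alpha\sim\theta$ at $s$ and at $s'$, with the same sign, then $\pm\alpha\sim\theta$ in between.
\end{enumerate}
The kernel of $R_{\le\theta}R_{\le\theta}^*$ at $(s,s')$ is bounded by $C\lambda$ times the measure of the set of $y$ lying in the sectors at both $s$ and $s'$. We integrate in $s'$ first and use a). Schur's test then gives the second estimate.

For the first estimate, split $R_\theta$ according to the components of the support of its angular cutoff. Write the kernel of $R_\theta R_\theta^*$ as an integral in polar coordinates $(r,\vartheta)$ about $\gamma(s)$. The phase is $\lambda\Phi$, where
\[
\Phi=d(\gamma(s'),y)-d(\gamma(s),y)=-\int_s^{s'}\cos\alpha(s'',y)\,ds''.
\]
We have $\partial_\vartheta\alpha(s'',y)=1+O(|s''-s|)$. By b), $|\partial_\vartheta\Phi|\gtrsim\theta|s-s'|$ on the support of the amplitude. For $\theta=2\theta_0$ this holds simply because the arc is short. Also $|\partial_\vartheta^j\Phi|\lesssim|s-s'|$ for $j=2,3$. The amplitude is smooth at scale $\theta$ in $\vartheta$ and is supported on a set of measure $O(\theta)$. Two integrations by parts bound the kernel by $C\lambda\theta(1+\lambda\theta^2|s-s'|)^{-2}$, and Schur's test finishes the proof.
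\end{proof}

\subsection{Proof of Theorem \ref{thm:restr}}
By \eqref{e:repr} it suffices to estimate $Rf$, where $f=\Pi_{\lambda,T}f$ and $\|f\|\le2$. Let $1\le K\le T^{1/4}$, and suppose that $\theta'\ge K\lambda^{-1/2}$. Since $\log\lambda\le T^{1/16}$, \eqref{e:mass} gives
\begin{equation}\label{e:point}
\|R_{\le\theta'}f\|_{L^\infty}^2\lesssim K^{-2}\lambda\theta',\qquad\|R_\theta f\|_{L^\infty}^2\lesssim K^{-2}\lambda\theta\quad(\theta>\theta').
\end{equation}

\subsubsection*{When $q\ge4$ or $\sigma=\infty$}
Take $K=T^{1/4}$ and $\theta'\sim K\lambda^{-1/2}$. By \eqref{e:point} and Lemma \ref{lem:flux}, each of the $O(\log\lambda)$ terms in \eqref{e:decomp}, applied to $f$, satisfies $\|\cdot\|_{L^4(\gamma)}^4\lesssim K^{-2}\lambda$. Therefore
\begin{equation}\label{e:L4}
\|Rf\|_{L^4(\gamma)}\lesssim\lambda^{1/4}T^{-1/8}\log\lambda\le\lambda^{1/4}T^{-1/16}.
\end{equation}
This proves \eqref{e:restr} for $\sigma=\infty$ and $q\le4$, with constants which are uniform over unit geodesic segments. Interpolation with \eqref{e:sup} gives the case $q\ge4$ for all $\sigma$.

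\subsubsection*{When $2<q<4$ and $\sigma<\infty$}
Let $\theta_*=\lambda^{-\sigma/(2\sigma+1)}$, so that
\[
\lambda\theta_*^{1+1/\sigma}=\theta_*^{-1}=\lambda^{2\rho(2,\sigma)}.
\]
An interval on which $\int|\kappa|\le C\theta$ has length $O(\theta^{1/\sigma})$. So Lemma \ref{lem:flux} and \eqref{e:decomp} with $\theta'\sim\theta_*$ give $\|Rf\|_{L^2(\gamma)}\lesssim\lambda^{\rho(2,\sigma)}$. The exponent $\rho(q,\sigma)$ is affine in $1/q$ for $2\le q\le4$, and $\rho(4,\sigma)=1/4$. Hence \eqref{e:restr} follows from \eqref{e:L4} and H\"older's inequality.

\subsubsection*{When $q=2$ and $2\le\sigma<\infty$}
Take
\[
K=\min\big(T^{1/4},\lambda^{1/(4\sigma+2)}\big),\qquad\theta'\sim K^{1/4}\theta_*,\qquad\ell=K\theta_*^{1/\sigma},
\]
with $\theta'\ge K^{1/4}\theta_*$. Then $\theta'\ge K\lambda^{-1/2}$. We bound the three contributions to $\|Rf\|_{L^2(\gamma)}^2$.
\begin{itemize}
\item The terms with $\theta>\theta'$ contribute $O(1/\theta')=O(K^{-1/4}\theta_*^{-1})$.
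\item On $\{\dist(s,Z)\le\ell\}$, by \eqref{e:point}, $R_{\le\theta'}f$ contributes $O(\ell K^{-2}\lambda\theta')=O(K^{-3/4}\theta_*^{-1})$.
\item On the remaining arcs $|\kappa|\gtrsim\ell^{\sigma-1}$. By Lemma \ref{lem:flux}, $R_{\le\theta'}f$ contributes $O(\lambda\theta'^2\ell^{1-\sigma})=O(K^{-1/2}\theta_*^{-1})$ there.
\end{itemize}
Since $K\ge T^{1/(4\sigma+2)}$, this completes the proof.\qed

\begin{proof}[Proof of Corollary \ref{cor:Lq}]
Sogge's bound holds for $C^{1,1}$ metrics \cite{Smi06}. Interpolating the case $q=\frac{2(n+1)}{n-1}$ with \eqref{e:sup} gives the first assertion.

Now let $n=2$ and let $u=\Pi_{\lambda,T}u$ have norm one. Blair and Sogge \cite[Theorem 1.1]{BS17} proved that
\[
\|u\|_{L^5(M)}\lesssim\lambda^{\mu(5)}\sup_{\mathcal T}\|u\|_{L^2(\mathcal T)}^{1/5},
\]
where $\mathcal T$ ranges over the $\lambda^{-1/2}$-neighborhoods of unit geodesic segments. Their proof uses finitely many derivatives of the metric, and we take $k_0$ accordingly. Locally, each $\mathcal T$ is covered by the geodesics normal to a transversal segment of length $O(\lambda^{-1/2})$. So Theorem \ref{thm:restr} gives $\|u\|_{L^2(\mathcal T)}\lesssim T^{-1/16}$. This settles $q=5$, and we interpolate with $q=2$ and $q=6$.
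\end{proof}

\section{Proof of Proposition \ref{prop:main}}\label{sec:prop}

It suffices to consider $t>0$. For \emph{ii)} it suffices to argue, for each $m\in\N$, on the event that the Gaussian curvature is at most $-1/m$. The constants may depend on $m$. We treat both parts together. We write $\phi$ for $\phi_x$ or $\phi_{x,\vartheta_0,\theta}$, and set $\theta=1$ in case \emph{i)}.

\subsection{Reduction to one scale of the perturbation}
We claim that, for each fixed choice of the parameters $\lambda,x,t$ (and $\vartheta_0,\theta$),
\begin{equation}\label{e:tail}
\mathbb P\Big(|\inp{e^{-itA}\phi}{\phi}|>C\big(T^{-1}+(\lambda\theta^2)^{-1}\big)\Big)\le e^{-2T}.
\end{equation}
In case \emph{ii)}, the event in \eqref{e:tail} is intersected with the curvature event above.

This claim implies the proposition. Indeed, for $\lambda\sim2^j$ the quantity $\inp{e^{-itA}\phi}{\phi}$ is Lipschitz in the parameters, with constant $O(2^{2j})$. It therefore suffices to control it on a maximal $2^{-10j}$-separated subset of the parameter set, which has $O(2^{Cj})$ elements. Since $T\ge(\log\lambda)^{16}$, the Borel--Cantelli lemma applies.

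We now fix the parameters and put $L=L(\lambda)$. Let $\psi_1,\dots,\psi_N$ be those $\psi_{L,i}$ whose support does not meet $D_x$. We call these functions, and the corresponding variables $X_{L,i}$, \emph{active}. We have $N\lesssim L^n$.

By \eqref{e:scales} we can divide $[-1,1]$ into equal intervals of length $2a/(\lambda\eps_L)$, where
\[
N^2\le a\le2N^2 .
\]
We condition on all variables which are not active, and on the interval containing each active one. Let $g_*$ be the metric obtained by moving each active variable to the midpoint of its interval. Then
\begin{equation}\label{e:W}
g=e^{-2W/\lambda}g_*,\qquad W=W_\omega=\sum_{i=1}^N\omega_i\psi_i,
\end{equation}
and $\omega$ is uniformly distributed on $[-a,a]^N$. Since $W=0$ on $D_x$, the function $\phi$ does not depend on $\omega$. Moreover,
\begin{equation}\label{e:sizes}
\|W\|_{C^j}\lesssim aL^j\quad(j\le2),\qquad\lambda^{-1}a^2L^2\lesssim L^{-2}.
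\end{equation}
In particular $g-g_*=o(1)$ in $C^2$. So in case \emph{ii)} we may assume that $g_*$ has curvature at most $-1/(2m)$.

We prove \eqref{e:tail} for the conditional probability, uniformly in the conditioning. From now on all norms, distances and geodesics refer to $g_*$.

\subsection{Linearization}
Put
\[
H=\frac{-\Delta_{g_*}-\lambda^2}{2\lambda},\qquad U_\omega(t)=e^{-it(H+W_\omega)}.
\]

\begin{lem}\label{lem:linear}
For $\omega\in[-a,a]^N$ and $0\le t\le4T$,
\[
\inp{e^{-it(A-\lambda)}\phi}{\phi}=\inp{U_\omega(t)\phi}{\phi}+O(T^{-1}).
\]
\end{lem}

\begin{proof}
Let $v=-W/\lambda$. Multiplication by $e^{nv/2}$ is unitary from $L^2(dg)$ to $L^2(dg_*)$, and it fixes $\phi$. It transforms $(A^2-\lambda^2)/2\lambda$ into a self-adjoint operator $H_\omega$. Differentiating the formula for $\phi$, and using $\theta\ge\lambda^{-1/2}$, we find
\[
\|H_\omega\phi\|=\|H\phi\|\lesssim1+(\lambda\theta^2)^{-1}\lesssim1 .
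\]
For $\tau\ge0$, the number $h=(\tau^2-\lambda^2)/2\lambda$ satisfies $h-(\tau-\lambda)=(\tau-\lambda)^2/2\lambda$ and $|\tau-\lambda|\le2|h|$. Hence
\[
|e^{-it(\tau-\lambda)}-e^{-ith}|\lesssim(t/\lambda)^{1/2}|h|.
\]
By the spectral theorem we may replace $e^{-it(A-\lambda)}$ by $e^{-itH_\omega}$, with an error $O(T^{-1})$.

The formula for the Laplacian of a conformal metric gives
\[
e^{2v}H_\omega=H+\tfrac\lambda2(1-e^{2v})+\lambda^{-1}P,
\]
where $P$ is a first order operator with coefficients $O(\|v\|_{C^2})$. We have $\frac\lambda2(1-e^{2v})=W+O(a^2/\lambda)$ and $\|\nabla f\|\lesssim\lambda(\|f\|+\|H_\omega f\|)$. So \eqref{e:sizes} yields
\[
\|(H_\omega-H-W)f\|\lesssim L^{-2}\big(\|f\|+\|H_\omega f\|\big).
\]
We apply this to $f=e^{-isH_\omega}\phi$ in Duhamel's formula. The resulting error is $O(TL^{-2})=O(T^{-1})$.
\end{proof}

\subsection{Spreading of the initial wave}
The next lemma contains all the geometry that we need.

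\begin{lem}\label{lem:spread}
There is a time $s_*$, with $s_*=3r_1$ in case i) and $s_*\le C_1\log\lambda$ in case ii), for which the following holds. There are functions $\Theta_1,\dots,\Theta_N\ge0$ on $M$, a finite sum $w=\sum_jw_j\in L^2(M)$, and vectors $v_j\in\{0,1\}^N$, all independent of $\omega$, such that
\begin{equation}\label{e:wkb}
\|U_\omega(s_*)\phi-e^{-i\omega\cdot\Theta}w\|\lesssim T^{-1}+(\lambda\theta^2)^{-1},\qquad\omega\in[-a,a]^N,
\end{equation}
and
\begin{gather}
\|w\|\lesssim1,\qquad\|w_j\|\lesssim L^{-1/2},\qquad\sum_i\Theta_i\le s_*+2r_0,\label{e:pieces}\\
\sum_jv_{j,i}\lesssim1\ \text{ for each }i,\qquad v_j\cdot\Theta\ge r_1\ \text{ on }\supp w_j.\label{e:tubes}
\end{gather}
\end{lem}

\begin{proof}
We use polar coordinates about $x$, on $B(x,10r_1)$ in case \emph{i)} and on the universal cover in case \emph{ii)}. Write $\phi=e^{i\lambda r}J^{-1/2}\beta(r)b_0(\vartheta)$, and define
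\[
\Theta_i(r,\vartheta)=\int_0^r\psi_i(r',\vartheta)\,dr',\qquad
G_s=e^{-i\omega\cdot\Theta}J^{-1/2}\beta(r-s)b_0(\vartheta).
\]
Since $W=0$ on $B(x,3r_0)$, we have $e^{i\lambda r}G_0=\phi$. Using $\Delta r=\partial_r\log J$, we compute
\begin{equation}\label{e:residual}
(i\partial_s-H-W)\big(e^{i\lambda r}G_s\big)=\frac1{2\lambda}e^{i\lambda r}\Delta G_s .
\end{equation}
For $s\le s_*$ the support of $G_s$ will embed in $M$. We take $w=e^{i\lambda r}J^{-1/2}\beta(r-s_*)b_0(\vartheta)$. We regard $w$ and the $\Theta_i$ as functions on $M$ through this embedding, and set $\Theta_i=0$ off $\supp w$. The first and third bounds in \eqref{e:pieces} are then clear. By Duhamel's formula, the left side of \eqref{e:wkb} is at most
\begin{equation}\label{e:duhamel}
\frac1{2\lambda}\int_0^{s_*}\|\Delta G_s\|\,ds .
\end{equation}

\smallskip\noindent\emph{Case i).}
Here $b_0=1$ and $\|\Delta G_s\|\lesssim a^2L^2$, so \eqref{e:wkb} follows from \eqref{e:sizes}.

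Partition $\mathbb S^{n-1}$ into sets $E_j$ of diameter $O(1/L)$, each containing a ball of radius $\sim1/L$. Put
\[
w_j=\mathbf 1_{E_j}(\vartheta)\,w,\qquad V_j=\{2r_1\le r\le3r_1,\ \vartheta\in E_j\}.
\]
Then $\|w_j\|^2\lesssim L^{1-n}\le L^{-1}$. Let $v_{j,i}=1$ if $\supp\psi_i$ meets $V_j$, and $v_{j,i}=0$ otherwise. Each $\supp\psi_i$ meets boundedly many $V_j$. Every $\psi_{L,i}$ whose support meets $V_j$ is active, so $v_j\cdot\psi=1$ on $V_j$. Each ray from $x$ to $\supp w_j$ has run through $V_j$ for time $r_1$. This proves \eqref{e:tubes}.

\smallskip\noindent\emph{Case ii).}
The metric on the cover is $dr^2+J^2d\vartheta^2$. Let $\mathcal K$ be its Gaussian curvature and let $\mathfrak u=\partial_r\log J$. Then $\partial_r\mathfrak u+\mathfrak u^2+\mathcal K=0$. By comparison, $\mathfrak u\gtrsim1$ for all $r>0$, and $\partial_rJ\lesssim1+J$. In particular $J$ grows exponentially, and
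\begin{equation}\label{e:intJ}
\int_0^rJ(r',\vartheta)^j\,dr'\lesssim J(r,\vartheta)^j,\qquad j\ge1 .
\end{equation}
Differentiating the Riccati equation in $\vartheta$ gives
\[
\partial_r(J^2\partial_\vartheta\mathfrak u)=-J^2\partial_\vartheta\mathcal K,\qquad
\partial_r(J^2\partial_\vartheta^2\mathfrak u)=-J^2\big(\partial^2_\vartheta\mathcal K+2(\partial_\vartheta\mathfrak u)^2\big).
\]
Since $|\partial_\vartheta\mathcal K|\lesssim J$, the first identity and \eqref{e:intJ} give $|\partial_\vartheta\mathfrak u|\lesssim J$, and then $|\partial_\vartheta\log J|\lesssim J$. Now
\[
\nabla_{\partial_\vartheta}\partial_\vartheta=-J\,\partial_rJ\,\partial_r+(\partial_\vartheta\log J)\,\partial_\vartheta .
\]
Hence $|\partial_\vartheta^2f|\lesssim(J+J^2)\|f\|_{C^2(M)}$ for functions $f$ on $M$. We apply this to $\mathcal K$ and to $W$, and use \eqref{e:intJ} again. For $r\ge r_0$ and $j=1,2$ we obtain
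\begin{equation}\label{e:distort}
|\partial_\vartheta^j\log J|\lesssim J^j,\qquad|\partial_\vartheta^j(\omega\cdot\Theta)|\lesssim aL^jJ^j .
\end{equation}

Let $J_0(r)=J(r,\vartheta_0)$, and let $\delta_0\ll r_0$ be a small constant. By \eqref{e:distort}, $|\partial_\vartheta(1/J)|\lesssim1$. Therefore
\[
J(r,\vartheta)\sim J_0(r)\qquad\text{if }|\vartheta-\vartheta_0|\le2\theta\text{ and }\theta J_0(r)\le\delta_0 .
\]
Define $r_*$ by $\theta J_0(r_*+5r_1)=\delta_0$. If $\theta_0$ is small and $C_1$ is large, then $30r_1\le r_*\le C_1\log\lambda$.

For $r\in[r_*-20r_1,r_*]$, the central geodesic projects to a minimizing segment in $M$. So the values of $r$ in this range at which it lies in $B(x,3r_1)$ are contained in an interval of length $6r_1$. We can therefore choose
\[
[s_*-r_1,s_*]\subset[r_*-20r_1,r_*]
\]
on which the central geodesic stays outside $B(x,3r_1)$.

For $s\le s_*$ the support of $G_s$ has diameter at most $r_0+C\delta_0$, so it embeds in $M$. We have $\Delta=\partial_r^2+\mathfrak u\partial_r+(J^{-1}\partial_\vartheta)^2$. Hence \eqref{e:distort} gives
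\[
\|\Delta G_s\|\lesssim\big(\theta J_0(s+r_0)\big)^{-2}+a^2L^2 .
\]
Since $J_0$ grows exponentially, \eqref{e:duhamel} is $O\big((\lambda\theta^2)^{-1}+L^{-2}\log\lambda\big)$. This proves \eqref{e:wkb}.

Finally, split $[\vartheta_0-\theta,\vartheta_0+\theta]$ into $L$ equal intervals $E_j$. Put $w_j=\mathbf 1_{E_j}(\vartheta)w$, so that $\|w_j\|^2\lesssim1/L$. Let $V_j\subset M$ be the projection of
\[
\{s_*-r_1\le r\le s_*,\ \vartheta\in E_j\}.
\]
For $|r-s_*|\le2r_1$ and $|\vartheta-\vartheta_0|\le2\theta$ we have $\theta J\sim\delta_0$. Thus $(r,(\vartheta-\vartheta_0)/\theta)$ is a bi-Lipschitz chart on $M$ in this range. In this chart the $V_j$ are parallel strips of width $2/L$, and they lie outside $B(x,2r_1)$. We define $v_j$ as in case \emph{i)}, and \eqref{e:tubes} follows in the same way.
\end{proof}

\subsection{Handling the later evolution}
Beyond the time $s_*$ we use only the following abstract estimate.

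\begin{prop}\label{prop:hol}
Let $H$ be any self-adjoint operator on $L^2(M)$, and let $S,C_0\ge1$. Let $\psi_i,\Theta_i$, $1\le i\le N$, be nonnegative measurable functions with $\sum_i\psi_i\le1$ and $\sum_i\Theta_i\le S$. Let $\phi\in L^2(M)$, let $w=\sum_jw_j$ be a finite sum in $L^2(M)$, and let $v_j\in\{0,1\}^N$. Assume that
\[
\|\phi\|,\|w\|\le C_0,\quad\|w_j\|\le\eps,\quad\sum_jv_{j,i}\le C_0,\quad v_j\cdot\Theta\ge C_0^{-1}\text{ on }\supp w_j .
\]
For $0\le t\le S$ set
\[
F(\omega)=\big\langle e^{-it(H+\omega\cdot\psi)}e^{-i\omega\cdot\Theta}w,\phi\big\rangle .
\]
If $\omega$ is uniformly distributed on $[-a,a]^N$ with $a\ge N^2$, then for every $p\in\N$,
\[
\big(\mathbb E|F|^{2p}\big)^{1/p}\le C\,p\,S\,\eps,
\]
where $C$ depends only on $C_0$.
\end{prop}

We prove this in the next section. Assuming it, we finish the proof of Proposition \ref{prop:main}.

\begin{proof}[Proof of \eqref{e:tail}]
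The times $t$ in Proposition \ref{prop:main} satisfy $s_*\le t\le4T$. By Lemmas \ref{lem:linear} and \ref{lem:spread} and the unitarity of $U_\omega(t-s_*)$,
\[
|\inp{e^{-itA}\phi}{\phi}|\le|F(\omega)|+C\big(T^{-1}+(\lambda\theta^2)^{-1}\big),
\]
where $F(\omega)=\inp{U_\omega(t-s_*)e^{-i\omega\cdot\Theta}w}{\phi}$. We apply Proposition \ref{prop:hol} with
\[
S=5T,\qquad\eps=CL^{-1/2}\le CT^{-4},\qquad p=\lceil T\rceil .
\]
This gives $(\mathbb E|F|^{2p})^{1/(2p)}\le C'T^{-1}$. By Markov's inequality, $|F|>eC'T^{-1}$ with probability at most $e^{-2T}$.
\end{proof}

\section{Proof of Proposition \ref{prop:hol}}\label{sec:hol}

Write $U_\omega(t)=e^{-it(H+\omega\cdot\psi)}$. The perturbation is bounded, so the Dyson series shows that $U_\omega(t)$ is an entire function of $\omega\in\mathbb C^N$. If $t\ge0$ and $\operatorname{Im}\omega_i\le0$ for all $i$, then $\|U_\omega(t)\|\le1$. Indeed,
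\[
\partial_t\|U_\omega(t)f\|^2=2\inp{(\operatorname{Im}\omega\cdot\psi)U_\omega(t)f}{U_\omega(t)f}\le0 .
\]
In this section, implicit constants depend only on $C_0$.

\subsection{The sum of the derivatives}
Let $\omega$ be real and put $f=e^{-i\omega\cdot\Theta}w$. Duhamel's formula gives
\begin{equation}\label{e:deriv}
\partial_{\omega_i}F=-i\int_0^t\inp{\psi_iU_\omega(s)f}{U_\omega(s-t)\phi}\,ds-i\inp{\Theta_if}{U_\omega(-t)\phi}.
\end{equation}
We take absolute values inside the integrals over $M$ and sum in $i$. Using $\sum\psi_i\le1$ and $\sum\Theta_i\le S$, we get
\begin{equation}\label{e:influence}
\sum_i|\partial_{\omega_i}F|\le(t+S)\|w\|\|\phi\|\lesssim S .
\end{equation}
This bound does not depend on $N$.

\subsection{Expression for $F$ as a divergence}
Let $F_j$ be defined as $F$ is, with $w_j$ in place of $w$, so that $F=\sum_jF_j$. For real $\omega$ and $y\ge0$, the operator $U_{\omega-iyv_j}(t)$ is a contraction. On $\supp w_j$ we have
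\[
|e^{-i(\omega-iyv_j)\cdot\Theta}|=e^{-y\,v_j\cdot\Theta}\le e^{-y/C_0}.
\]
Consequently,
\[
|F_j(\omega-iyv_j)|\le C_0\,\eps\,e^{-y/C_0}.
\]
By Duhamel's formula, the first derivatives of $F_j$ at $\omega-iyv_j$ obey the same bound times $2S$. We may therefore define the $C^1$ function
\[
\widetilde F_j(\omega)=i\int_0^\infty F_j(\omega-iyv_j)\,dy,\qquad\omega\in\R^N .
\]
Write $\partial_j=v_j\cdot\nabla_\omega$. The Cauchy--Riemann equations give $(\partial_jF_j)(\omega-iyv_j)=i\partial_y[F_j(\omega-iyv_j)]$. Hence $\partial_j\widetilde F_j=F_j$, and we have shown that
\begin{equation}\label{e:div}
F=\sum_j\partial_j\widetilde F_j,\qquad|\widetilde F_j|\lesssim\eps .
\end{equation}

\subsection{Integration by parts}
Let $Q=[-a,a]^N$ and $Q'=(1+\frac1N)Q$, so that $|Q'|\le e|Q|$. Take a product of one-dimensional cutoffs $\varrho\in C_c^\infty(Q')$ with
\[
0\le\varrho\le1,\qquad\varrho=1\text{ on }Q,\qquad|\partial_{\omega_i}\varrho|\lesssim N/a .
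\]
Since $a\ge N^2$, we have $\sum_i|\partial_{\omega_i}\varrho|\lesssim1$. Put $G=\varrho F$. Then $|G|\lesssim1$. By \eqref{e:influence} and $\sum_jv_{j,i}\le C_0$,
\[
\sum_j\big(|\partial_jG|+|\partial_j\varrho|\big)\lesssim S .
\]
Using \eqref{e:div} and integrating by parts, we obtain
\begin{align*}
\int|G|^{2p}d\omega&=\sum_j\int(\partial_j\widetilde F_j)\,\varrho\,\overline G\,|G|^{2p-2}d\omega\\
&=-\sum_j\int\widetilde F_j\,\partial_j\big(\varrho\,\overline G\,|G|^{2p-2}\big)d\omega
\ \lesssim\ p\,S\,\eps\int_{Q'}|G|^{2p-2}d\omega .
\end{align*}
H\"older's inequality on $Q'$ now gives
\[
\Big(\frac1{|Q'|}\int_{Q'}|G|^{2p}d\omega\Big)^{1/p}\lesssim p\,S\,\eps .
\]
Since $G=F$ on $Q$ and $|Q'|\le e|Q|$, the proposition follows.\qed

\section{On the optimality of the estimates}

\subsection{The power of $T$}
As a bound for the projections, \eqref{e:sup} is sharp. By \eqref{e:weyl}, $\mu_x([\lambda,\lambda+1])\gtrsim\lambda^{n-1}$. Splitting this interval into $O(T)$ windows, we find $\lambda'\in[\lambda,\lambda+1]$ with
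\[
\|\Pi_{\lambda',T}\|_{L^2\to L^\infty}\gtrsim\lambda^{\frac{n-1}2}T^{-\frac12}.
\]
In the same way, whenever \eqref{e:OR} is attained along a sequence of frequencies, \eqref{e:restr} cannot hold with $c>1/2$. We have not optimized the values of $c$, nor the exponent $1/(16k)$. For individual eigenfunctions in negative curvature, much stronger bounds are expected \cite{IS95,BGT07}.

\subsection{The hypotheses}
Theorem \ref{thm:weyl} fails on the round sphere, so some metrics must be excluded.

The curvature assumption in Theorem \ref{thm:restr} cannot be dropped for $q=2$ and $\sigma=\infty$. A nondegenerate elliptic closed geodesic $\gamma$ persists under $C^2$-small perturbations of the metric. Along a sequence of frequencies it carries normalized Gaussian beams $u$ with
\[
\|(A-\lambda)u\|\lesssim\lambda^{-1/2},\qquad\|u\|_{L^2(\gamma)}\sim\lambda^{1/4};
\]
see Ralston \cite{Ral76}. Applying \eqref{e:OR} on unit intervals, we see that the part of $u$ with spectrum outside $[\lambda-1/T,\lambda+1/T]$ has $L^2(\gamma)$ norm $O(T\lambda^{-1/4})$. So there is no gain over $\lambda^{1/4}$ for windows of width $1/T$, on an open set of metrics.

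\end{document}
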